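\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divisor}{div}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\rhobar}{\overline{\rho}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\begin{document}

\title[Modularity over real quadratic fields]{A Short Proof of Modularity for Elliptic Curves\\ over Real Quadratic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof, free of machine computation, of the theorem of Freitas, Le Hung and Siksek that every elliptic curve over a real quadratic field is modular. It is a simplified real form of a prime switch due to OpenAI, and is valid over any totally real field.
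\end{abstract}
\maketitle

\part{Introduction}

\section{Summary of Results}

Elliptic curves over $\Q$ are modular, by the work of Wiles \cite{Wiles}, Taylor and Wiles \cite{TW}, and Breuil, Conrad, Diamond and Taylor \cite{BCDT}. Freitas, Le Hung and Siksek \cite{FLS} extended this to real quadratic fields. Much of their proof concerns the elliptic curves whose mod $3$, $5$ and $7$ images are all small. These are treated by a computer-assisted study of quadratic points on seven modular curves, of genus up to $153$. In the proof given here there are no such exceptions, and no Diophantine problem has to be solved.

\bigskip

We regard number fields as subfields of $\C$, put $\zeta_m=e^{2\pi i/m}$ and $G_K=\Gal(\overline{\Q}/K)$, and fix an embedding $\overline{\Q}\hookrightarrow\overline{\Q}_\ell$ for each prime $\ell$. Let $K$ be totally real. A Hilbert cuspidal eigenform $\ff$ over $K$ of parallel weight $2$ has irreducible representations $\rho_{\ff,\ell}:G_K\to\GL_2(\overline{\Q}_\ell)$ attached to it, with $\tr\rho_{\ff,\ell}(\Frob_\fq)=a_\fq(\ff)$ for almost all primes $\fq$. We call an $\ell$-adic representation \textbf{modular} if it is isomorphic to some $\rho_{\ff,\ell}$; by Chebotarev's theorem this is a condition on traces of Frobenius. A mod $\ell$ representation is \textbf{modular} if it has the same semisimplification as some $\rhobar_{\ff,\ell}$. An elliptic curve $E/K$ is \textbf{modular} if the representation $\rho_{E,\ell}$ on its Tate module is modular for one, and hence every, $\ell$. In that case $\ff$ has rational eigenvalues and, taking it to be new, $\mathrm{L}(E,s)=\mathrm{L}(\ff,s)$ by \cite{Carayol}, \cite{Taylor}.

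\begin{thm}[Freitas, Le Hung and Siksek]\label{thm:quad}
Every elliptic curve over a real quadratic field is modular.
\end{thm}

The degree of the field plays no part in the argument, so we prove the following.

\begin{thm}\label{thm:main}
Every elliptic curve over a totally real field is modular.
\end{thm}

The proof has three steps.
\begin{enumerate}
\item[Step I] (an auxiliary variety): a quadratic twist of $E$ is a quotient of an abelian variety $A$ with real multiplication, which has a second elliptic quotient $E^\prime$ with large mod $5$ image.
\item[Step II] (3--5 switching): $E^\prime$ is modular, by Wiles' argument.
\item[Step III] ($p$--3--$p$ switching): three congruences between factors of $A$ carry modularity from $E^\prime$ to $E$.
\end{enumerate}

To state the outcome of Step I, let $n\ge 3$ be odd, and let $\Z[\sigma]$ be the group ring of a cyclic group $\langle\sigma\rangle$ of order $n$. Write $\OO$ for the subring fixed by $\sigma\mapsto\sigma^{-1}$. It is spanned by $1$ and the elements $\sigma^k+\sigma^{-k}$, so that
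\[
\OO=\Z[\theta],\qquad \theta=2-\sigma-\sigma^{-1}.
\]

\begin{prop}\label{prop:A}
Let $E$ be an elliptic curve over a number field $K$. Let $n\ge3$ be odd, let $N$ be a positive multiple of $n$, and put $L=K(\zeta_n+\zeta_n^{-1})$. There is a polarized abelian variety $A/L$, on which $\OO$ acts by self-adjoint endomorphisms defined over $L$, such that
\begin{enumerate}
\item[(i)] $H_1(A(\C),\Z)$ is free of rank $2$ over $\OO$;
\item[(ii)] $A/\theta A$ is the base change to $L$ of a quadratic twist $E^*/K$ of $E$;
\item[(iii)] in a suitable basis, the image of $G_{K(\zeta_N)}$ in $\Aut_\OO(A[N])\cong\GL_2(\OO/N\OO)$ contains
\begin{equation}\label{eqn:matrices}
\begin{pmatrix}1&\theta\\0&1\end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix}1&0\\ \theta&1\end{pmatrix}.
\end{equation}
\end{enumerate}
\end{prop}

Sections~\ref{sec:inputs} and~\ref{sec:hilbert} collect the results that we quote. Steps II and III are carried out in Sections~\ref{sec:35} and~\ref{sec:p3p}. Proposition~\ref{prop:A} is proved in Sections~\ref{sec:covers} and~\ref{sec:twists}.

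\medskip

\noindent\textbf{Earlier Work.}
The lifting theorems of Thorne \cite{Thorne} and Kalyanswamy \cite{Kal} shorten the list of exceptional cases in \cite{FLS}. This led to modularity over totally real cubic fields \cite{DNS} and quartic fields not containing $\sqrt5$ \cite{Box}, again by computing points on modular curves. We need neither of those theorems. We also dispense with several ingredients of \cite{FLS}: the 3--7 switch, the classification of small images, the determination of quadratic points, the separate treatment of $\Q(\sqrt5)$, modularity over $\Q$, and Serre's modularity conjecture. In exchange we use Serre's open image theorem, and apply modularity lifting to factors of $A$ as well as to elliptic curves.

The central idea is due to OpenAI \cite{OpenAI}, where it is used to prove modularity over imaginary quadratic fields. The covers of Section~\ref{sec:covers}, their homology basis, the matrices \eqref{eqn:matrices} and the chain of congruences in Section~\ref{sec:p3p} all appear there. Behind that paper lie the Jacobians with real multiplication of Tautz, Top and Verberkmoes \cite{TTV}, Mestre \cite{Mestre} and Ellenberg \cite{Ellenberg}, and Darmon's chains of congruences \cite{Darmon}. We simplify the argument of \cite{OpenAI} in two ways.
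\begin{itemize}
\item We replace the Jacobian over $K(\zeta_n)$ by a Prym variety with the single endomorphism $\theta$. The two elliptic curves are then just $A/\theta A$ and $A/(\theta-3)A$. The ground field stays totally real, where modularity lifting requires no matching of reduction types and no genericity condition. This removes the local analysis of \cite{OpenAI}, the compact-type degeneration on which it rests, and the specialization by restriction of scalars.
\item We obtain both matrices \eqref{eqn:matrices} on one smooth curve, by rotating two discs. No singular fibres, semistable models or comparison of bases are needed.
\end{itemize}

No priority is claimed for Theorem~\ref{thm:main}. A recent article of Le Hung \cite{LeHung} on modularity over totally real fields is reported in \cite[Remark 1.1]{MPV}. We have not been able to consult it, so we cannot say how far it overlaps with the present proof, or which is the simpler. No result of \cite{FLS}, \cite{OpenAI} or \cite{LeHung} is assumed below.

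\part{Background}

\section{Modularity Lifting, Langlands--Tunnell and Descent}\label{sec:inputs}

We normalize Hodge--Tate weights so that the cyclotomic character has weight $1$.

\begin{thm}[Modularity lifting]\label{thm:lift}
Let $F$ be totally real and $\ell$ an odd prime. Let $\rho:G_F\to\GL_2(\overline{\Q}_\ell)$ be continuous and unramified almost everywhere. Assume that
\begin{enumerate}
\item[(i)] $\rho$ is de Rham at the places above $\ell$, with Hodge--Tate weights $\{0,1\}$ for every embedding $F\hookrightarrow\overline{\Q}_\ell$;
\item[(ii)] $\rhobar$ is modular;
\item[(iii)] $\rhobar\vert_{G_{F(\zeta_\ell)}}$ is absolutely irreducible.
\end{enumerate}
Then $\rho$ is modular.
\end{thm}

This is \cite[Theorem 1.1]{KT}, after dualizing. Apart from an exceptional case with $\ell=5$, it comes from the work of Kisin \cite{Kisin}, Gee \cite{Gee}, and Barnet-Lamb, Gee and Geraghty \cite{BGG}, on which \cite{FLS} also depends. We take $\ell=5$ only for an elliptic curve, and there the exceptional case cannot occur \cite[Section 3]{KT}.

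\begin{thm}[Langlands \cite{Langlands}, Tunnell \cite{Tunnell}]\label{thm:LT}
If $E$ is an elliptic curve over a totally real field and $\rhobar_{E,3}$ is absolutely irreducible, then $\rhobar_{E,3}$ is modular.
\end{thm}

For the passage from weight $1$ to weight $2$, see \cite[Chapter 5]{Wiles} and \cite[Lemma 4.2]{DF}. We also use three standard facts about an elliptic curve $E$ over a totally real field $K$.
\begin{enumerate}
\item[(A)] If $E$ has complex multiplication over $\overline{\Q}$, then it is modular, by automorphic induction of its Hecke character \cite[Section 12]{JL}. If not, then $\rhobar_{E,p}(G_K)=\GL_2(\F_p)$ for almost all $p$ \cite{Serre}.
\item[(B)] If $L/K$ is a totally real solvable Galois extension and $\rho_{E,\ell}\vert_{G_L}$ is irreducible and modular, then $E$ is modular. This follows from cyclic base change \cite{Langlands}; see \cite[Lemma 5.1]{Thorne}.
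\item[(C)] If $E$ is modular, then so are its quadratic twists.
\end{enumerate}

\section{Hilbert Irreducibility}\label{sec:hilbert}

The following lemma serves for both switching arguments.

\begin{lem}\label{lem:hilbert}
Let $F$ be a number field, $S\subseteq\PP^1_F$ a non-empty open subset, $\cA\to S$ an abelian scheme, and $N\ge1$. There is a point $t\in S(F)$ with the following property: every automorphism of $\cA_t[N]$ induced by a loop in $S(\C)$ based at $t$ is also induced by an element of $G_{F(\zeta_N)}$.
\end{lem}
\begin{proof}
The \'etale fundamental group of $S$ acts on the fibres of $\cA[N]\sqcup\mu_N$; let $G$ be its finite image. By Hilbert's irreducibility theorem \cite[Sections 3.3 and 3.4]{Topics}, there is a $t\in S(F)$ for which the resulting map $G_F\to G$ is surjective. A loop in $S(\C)$ gives an element of $G$ acting trivially on $\mu_N$. Any preimage of this element in $G_F$ lies in $G_{F(\zeta_N)}$.
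\end{proof}

\part{Modularity Switching}

\section{3--5 Modularity Switching}\label{sec:35}

The next lemma is Wiles' switch \cite[Chapter 5]{Wiles}, in the form it takes in \cite[Theorem 3]{FLS}. We include the proof.

\begin{lem}\label{lem:35}
Let $E^\prime$ be an elliptic curve over a totally real field $F$. If $\rhobar_{E^\prime,5}\vert_{G_{F(\zeta_5)}}$ is absolutely irreducible, then $E^\prime$ is modular.
\end{lem}
\begin{proof}
Let $S/F$ be the fine moduli space of elliptic curves $E^{\prime\prime}$ equipped with an isomorphism $E^\prime[5]\to E^{\prime\prime}[5]$ that respects Weil pairings. Over $\C$ it is the quotient of the upper half-plane by $\Gamma(5)$, which has genus $0$. It has an $F$-point, given by $E^\prime$, and so is an open subset of $\PP^1_F$. The monodromy group of the universal curve is $\Gamma(5)$, which maps onto $\SL_2(\F_3)$. Thus Lemma~\ref{lem:hilbert} with $N=3$ gives a curve $E^{\prime\prime}/F$ with
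\[
\rhobar_{E^{\prime\prime},5}\cong\rhobar_{E^\prime,5},\qquad
\rhobar_{E^{\prime\prime},3}(G_{F(\zeta_3)})=\SL_2(\F_3).
\]
By Theorem~\ref{thm:LT} and Theorem~\ref{thm:lift} with $\ell=3$, the curve $E^{\prime\prime}$ is modular. Hence $\rhobar_{E^\prime,5}$ is modular, and Theorem~\ref{thm:lift} with $\ell=5$ applies to $E^\prime$.
\end{proof}

\section{$p$--3--$p$ Modularity Switching: Proof of Theorems~\ref{thm:quad} and~\ref{thm:main}}\label{sec:p3p}

We first deduce the theorems from Proposition~\ref{prop:A}, whose notation we keep. Let $\ell$ be a prime. By part (i), the action of $G_L$ on the Tate module $T_\ell(A)$ is a homomorphism $G_L\to\GL_2(\OO\otimes\Z_\ell)$. For an $n$-th root of unity $\xi$, substituting $\sigma\mapsto\xi$ gives a representation
\[
\rho_{\xi,\ell}\;:\;G_L\to\GL_2(\overline{\Z}_\ell).
\]
Over $\overline{\Q}_\ell$, this is the eigenspace of $\theta$ in $T_\ell(A)\otimes\overline{\Q}_\ell$ with eigenvalue $2-\xi-\xi^{-1}$.

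\begin{lem}\label{lem:systems}
Suppose that $K$, and hence $L$, is totally real.
\begin{enumerate}
\item[(a)] $\rho_{\xi,\ell}$ is unramified almost everywhere and satisfies condition (i) of Theorem~\ref{thm:lift}.
\item[(b)] If $\rho_{\xi,\ell}$ is modular for one $\ell$, then it is modular for all $\ell$.
\item[(c)] If $\xi^\prime/\xi$ has $\ell$-power order, then $\rhobar_{\xi,\ell}=\rhobar_{\xi^\prime,\ell}$.
\item[(d)] If $\ell\mid N$ and the order of $\xi$ has a prime factor other than $\ell$, then $\rhobar_{\xi,\ell}\vert_{G_{L(\zeta_\ell)}}$ is absolutely irreducible.
\end{enumerate}
\end{lem}
\begin{proof}
As a summand of the rational Tate module of an abelian variety, $\rho_{\xi,\ell}$ is unramified almost everywhere, and is de Rham with each Hodge--Tate weight equal to $0$ or $1$ \cite{Fontaine}. Since $\theta$ is self-adjoint, its eigenspaces are mutually orthogonal for the Weil pairing, which is therefore non-degenerate on each of them. So $\det\rho_{\xi,\ell}$ is the cyclotomic character, and the two weights at any embedding have sum $1$. This proves (a).

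Let $\fq\nmid\ell$ be a prime of good reduction for $A$. The trace of $\theta^k\Frob_\fq$ on $T_\ell(A)$ is the trace of an endomorphism of the reduction of $A$, so it is an integer independent of $\ell$ \cite[Section 19]{Mumford}. The projector onto our eigenspace is a polynomial in $\theta$ with coefficients in $\overline{\Q}$, also independent of $\ell$. Thus $\tr\rho_{\xi,\ell}(\Frob_\fq)$ is an algebraic number independent of $\ell$, and (b) follows.

A root of unity reduces to $1$ in $\overline{\F}_\ell$ exactly when it has $\ell$-power order. This gives (c). It also shows that, in (d), the image $(1-\xi)(1-\xi^{-1})$ of $\theta$ is non-zero in $\overline{\F}_\ell$. The reductions of the matrices \eqref{eqn:matrices} then have no common eigenvector. They lie in $\rhobar_{\xi,\ell}(G_{L(\zeta_\ell)})$ because $L(\zeta_\ell)\subseteq K(\zeta_N)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:quad} and~\ref{thm:main}]
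Let $K$ be totally real and $E/K$ an elliptic curve. By (A), we may assume that $\rhobar_{E,p}$ is surjective for some prime $p\ge7$. Apply Proposition~\ref{prop:A} with
\[
n=3p,\qquad N=15p.
\]
In view of Lemma~\ref{lem:systems}(b), we say that $\xi$ is modular if the $\rho_{\xi,\ell}$ are.

The substitutions $\sigma\mapsto1$ and $\sigma\mapsto\zeta_3$ send $\theta$ to $0$ and $3$. For $c=0$, $3$ we therefore have $\OO/(\theta-c)=\Z$, so $A/(\theta-c)A$ is an elliptic curve over $L$ with Tate module $T_\ell(A)/(\theta-c)T_\ell(A)$. Writing $E^\prime=A/(\theta-3)A$, we obtain
\[
\rho_{1,\ell}\cong\rho_{E^*,\ell}\vert_{G_L},\qquad
\rho_{\zeta_3,\ell}\cong\rho_{E^\prime,\ell}.
\]
By Lemma~\ref{lem:systems}(d) with $\ell=5$ and Lemma~\ref{lem:35}, the curve $E^\prime$ is modular. In other words, $\zeta_3$ is modular. Now consider the chain
\[
\zeta_3\;\xrightarrow{\ \ell=p\ }\;\zeta_3\zeta_p\;\xrightarrow{\ \ell=3\ }\;\zeta_p\;\xrightarrow{\ \ell=p\ }\;1 .
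\]
By Lemma~\ref{lem:systems}(c), the two ends of each arrow have the same mod $\ell$ representation. Theorem~\ref{thm:lift} carries modularity along the arrow, provided this representation is absolutely irreducible on $G_{L(\zeta_\ell)}$.

For the first two arrows, irreducibility is given by Lemma~\ref{lem:systems}(d). For the third, choose a finite abelian extension $M/K$ which contains $L(\zeta_p)$ and over which $E^*\cong E$. Then $\rhobar_{E^*,p}(G_M)=\rhobar_{E,p}(G_M)$ contains the commutator subgroup $\SL_2(\F_p)$ of $\GL_2(\F_p)$, and so is absolutely irreducible.

Hence $1$ is modular, that is, $E^*$ is modular over $L$. As $L/K$ is abelian and totally real, (B) shows that $E^*$ is modular over $K$. By (C), so is $E$.
\end{proof}

\noindent\textbf{Remark.}
The curves $E^*$ and $E^\prime$ are themselves congruent modulo $3$, but this is of no use when $\rhobar_{E,3}$ has small image. Multiplying both roots of unity by $\zeta_p$ gives a mod $3$ congruence that is absolutely irreducible whatever $\rhobar_{E,3}$ may be. This is why there are no exceptional curves.

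\part{The Auxiliary Abelian Variety}

\section{Cyclic Covers: Proof of Proposition~\ref{prop:A}}\label{sec:covers}

Let $E$ be an elliptic curve over a field of characteristic $0$, with origin $O$, and let $R$ be a rational point with $2nR\ne O$. There is a unique function $f_R$ on $E$ with
\begin{equation}\label{eqn:f}
\divisor(f_R)=(nR)-(-nR)-n(R)+n(-R),\qquad f_R(O)=1,
\end{equation}
because this divisor has degree $0$, sums to $O$, and does not involve $O$. The function $f_R(z)f_R(-z)$ has trivial divisor and value $1$ at $O$, so it equals $1$. Let $C_R$ be the smooth projective curve
\[
C_R\;:\;w^n=f_R(z),\qquad z\in E.
\]
The order of $f_R$ is $\pm1$ modulo $n$ at $\pm nR$, and $0$ modulo $n$ elsewhere. So $C_R\to E$ is totally ramified above the two points $\pm nR$ and unramified elsewhere. Thus $C_R$ is geometrically connected, and has genus $n$ by Riemann--Hurwitz. It has automorphisms
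\[
\sigma(z,w)=(z,\zeta_nw),\qquad \tau(z,w)=(-z,1/w),
\]
with $\tau^2=1$ and $\tau\sigma=\sigma^{-1}\tau$. In particular $\OO$ commutes with $\tau$, and so acts on
\[
H_R^-=\{x\in H_1(C_R(\C),\Z)\;:\;\tau x=-x\}
\]
when the ground field lies in $\C$.

Now let $E:y^2=g(x)$ be the curve of Proposition~\ref{prop:A}, and let $R$ vary. Put $B=E\setminus E[2n]$, and let $S\subset\PP^1_K$ be the image of $B$ under $x$. Over $S$ we have the family of quadratic twists, with a section,
\[
E_t\;:\;g(t)y^2=g(x),\qquad Q_t=(t,1).
\]
If $t=x(R)$, then $(x,y)\mapsto(x,y(R)y)$ identifies $(E_t,Q_t)$ with $(E,R)$. Form the divisor \eqref{eqn:f} on the total space, using the section $Q_t$. It is principal on every fibre and disjoint from the zero section, so it is the divisor of a function $f$ equal to $1$ along that section. Let $\mathcal C$ be the normalization of the total space in $w^n=f$. \'Etale locally, $\mathcal C$ is obtained by extracting an $n$-th root of a unit, or of a local equation for one of the two disjoint sections $\pm nQ_t$. Hence $\mathcal C\to S$ is smooth and proper, and its pullback to $B$ is the family of curves $C_R$.

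\begin{lem}\label{lem:twists}
There is a point $R_0\in B(\C)$ such that $H_{R_0}^-$ is a free $\OO$-module with a basis $a_0$, $b_0$ having the following properties.
\begin{enumerate}
\item[(a)] The images of $a_0$, $b_0$ form a basis of $H_1(E(\C),\Z)$.
\item[(b)] Each of the matrices \eqref{eqn:matrices} is the monodromy of a loop in $B(\C)$ based at $R_0$.
\end{enumerate}
\end{lem}

We postpone the proof to the next section.

\begin{proof}[Proof of Proposition~\ref{prop:A}]
Apply Lemma~\ref{lem:hilbert} to the relative Jacobian of $\mathcal C\to S$, and let $t\in S(K)$ be the resulting point. Put $E^*=E_t$, let $J/K$ be the Jacobian of $\mathcal C_t$, and let
\[
A=(1-\tau)J
\]
be the Prym variety of $\tau$, with the polarization induced from $J$. An element of $G_L$ conjugates $\sigma$ to $\sigma^{\pm1}$, so $\theta$ is defined over $L$. It commutes with $\tau$ and so preserves $A$. It is self-adjoint because the adjoint of $\sigma$ is $\sigma^{-1}$.

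The lattice $H_1(A(\C),\Z)$ is the kernel of $1+\tau$ on $H_1(\mathcal C_t(\C),\Z)$. Transport along a path in $S(\C)$ from $x(R_0)$ to $t$ commutes with $\sigma$, with $\tau$, and with projection to the elliptic curve. It therefore identifies this lattice with $H_{R_0}^-$, which proves (i). The projection $A\to E^*$ kills $\theta A$, and by Lemma~\ref{lem:twists}(a) it induces an isomorphism
\[
H_1(A(\C),\Z)/\theta H_1(A(\C),\Z)\cong H_1(E^*(\C),\Z).
\]
This proves (ii). By Lemma~\ref{lem:twists}(b), there are loops based at $t$ that act on $A[N]\subseteq J[N]$ by the matrices \eqref{eqn:matrices}. Part (iii) now follows from the choice of $t$.
\end{proof}

\section{Two Dehn Twists: Proof of Lemma~\ref{lem:twists}}\label{sec:twists}

Write $T=E(\C)=\C/(\Z\omega_1+\Z\omega_2)$, and denote $u\omega_1+v\omega_2$ by $(u,v)$ for real $u$, $v$. Let
\[
P=(1/4,1/4),\qquad R_0=P/n,\qquad f=f_{R_0},\qquad C=C_{R_0}(\C).
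\]
Let $I$ be the straight segment from $-P$ to $P$ through $0$. It contains all the zeros and poles of $f$. Let $a$ and $b$ be the loops $v=1/2$ and $u=1/2$, oriented so that $a\cdot b=1$. The complement $T\setminus I$ deformation retracts onto $a\cup b$.

\subsection{The Basis}
Integrating around the parallelogram $|u|,|v|\le1/2$ gives
\[
\frac{1}{2\pi i}\oint z\,\frac{df}{f}=2P-2nR_0=0.
\]
On pairing opposite sides, the left-hand side becomes $\pm m_a\omega_2\pm m_b\omega_1$, where the integers $m_a$, $m_b$ are the winding numbers of $f$ along $a$, $b$. So $m_a=m_b=0$, and $f$ has an $n$-th root on $T\setminus I$. The part of $C$ above $T\setminus I$ is therefore a disjoint union of $n$ sheets.

The loops $a$, $b$ meet at the $2$-torsion point $(1/2,1/2)$. As $n$ is odd, the involution $\tau$ fixes one of the $n$ points above it. Let $a_0$, $b_0$ be the lifts of $a$, $b$ through this fixed point. Since $z\mapsto-z$ reverses both $a$ and $b$, we have
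\begin{equation}\label{eqn:tau}
\tau a_0=-a_0,\qquad \tau b_0=-b_0 .
\end{equation}
For $j\in\Z/n\Z$ put $a_j=\sigma^ja_0$ and $b_j=\sigma^jb_0$, and give the number $j$ to the sheet containing them. A circuit of $P$ multiplies $w$ by $\zeta_n^{\pm1}$, so crossing $I$ changes the sheet number by $\pm1$.

We have $a_j\cdot b_j=1$, and loops on different sheets are disjoint. The intersection matrix of these $2n$ loops is thus unimodular. As $C$ has genus $n$, they form a basis of $H_1(C,\Z)$. In other words, $H_1(C,\Z)$ is free over $\Z[\sigma]$ on $a_0$, $b_0$. From \eqref{eqn:tau} and $\tau\sigma=\sigma^{-1}\tau$ we conclude that
\[
H_{R_0}^-=\OO a_0\oplus\OO b_0 .
\]
Part (a) holds because $a_0$, $b_0$ project to $a$, $b$.

\subsection{The Monodromy}
Consider the straight segment from $P$ to $(3/4,-1/4)$. In $T$ it joins $P$ to $-P$, and its midpoint is the $2$-torsion point $(1/2,0)$. Let $\Delta$ be a thin elliptical disc centred at $(1/2,0)$ and containing this segment in its interior. Then $\Delta$ is disjoint from $a$ and from the other three points of $T[2]$. Its boundary $\delta$ crosses $b$ twice and $I$ twice, and these crossings alternate.

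Identify $\Delta$ affinely with the unit disc, so that $z\mapsto-z$ acts on it as the half-turn. Choose a continuous function $\phi:[0,1]\to[0,1]$ that equals $1$ up to a radius beyond that of $\pm P$, and then decreases to $\phi(1)=0$. For $0\le s\le1$, let $h_s:T\to T$ rotate the circle of radius $r$ in $\Delta$ through the angle $2\pi s\phi(r)$, and fix everything outside $\Delta$. Each $h_s$ commutes with $z\mapsto-z$, and $h_1$ is a Dehn twist about $\delta$.

The loop $s\mapsto h_s(P)$ is contractible in $T$, so it equals $s\mapsto nR_s$ for a loop $R_s$ based at $R_0$. It avoids $T[2]$, so $R_s\in B(\C)$. Now $h_s$ carries the branch points $\pm P$ of $C$ to the branch points $\pm nR_s$ of $C_{R_s}$. By homotopy lifting, it lifts to a continuous family of homeomorphisms $\tilde h_s:C\to C_{R_s}(\C)$ starting at the identity, and $\tilde h_1$ induces the monodromy of the loop. Since $h_s(O)=O$ and $f_{R_s}(O)=1$ for all $s$, the map $\tilde h_1$ fixes the point $(O,1)$.

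The curve $\delta$ encloses both branch points, whose local monodromies are inverse to each other, so it has $n$ disjoint closed lifts. The product of the Dehn twists about these is a lift of $h_1$ fixing $(O,1)$, and hence equals $\tilde h_1$. Each lift of $\delta$ misses all the $a_j$. It meets the union of the $b_j$ in two points, with opposite signs. These points lie on consecutive sheets, because $\delta$ crosses $I$ once between them. These intersection numbers determine the homology classes of the lifts: suitably numbered and oriented, they are
\[
\delta_j=a_j-a_{j+1},\qquad j\in\Z/n\Z .
\]
The product of the twists acts on homology by $x\mapsto x\pm\sum_j(x\cdot\delta_j)\,\delta_j$ \cite[Proposition 6.3]{FM}. Therefore
\[
a_0\mapsto a_0,\qquad
b_0\mapsto b_0\pm(\delta_0-\delta_{-1})=b_0\pm(2a_0-a_1-a_{-1})=b_0\pm\theta a_0 .
\]
Monodromy commutes with $\sigma$ and $\tau$, so it acts $\OO$-linearly on $H_{R_0}^-$. Reversing the loop if necessary, we obtain the first matrix in \eqref{eqn:matrices}.

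Interchanging $u$ and $v$ leaves $P$ and $I$ unchanged, and interchanges $a$ and $b$. So the same argument, with a disc centred at $(0,1/2)$, gives the second matrix in the same basis. This proves (b). \qed

\end{document}
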